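\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{claim}{Claim}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{proposition*}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
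\newcommand{\CC}{\mathbb{C}}
\newcommand{\Xan}{X^{\mathrm{an}}}
\newcommand{\Xfin}{X^{\mathrm{fin}}}
\newcommand{\hu}{\widehat u}
\newcommand{\hA}{\widehat A}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Sk}{Sk}

\begin{document}
\title{Models of endomorphisms of projective space, using invariant valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a non-invertible endomorphism of $\PP^d$ over a complete algebraically closed non-archimedean field of residue characteristic $0$. We prove that $f$ has potential good reduction if and only if its entropy and its Lyapunov exponent both vanish, and that this holds as soon as $f$ extends to some projective model, however singular. Over $k((t))$ we prove that the Lyapunov exponent vanishes if and only if the Julia set lies in a skeleton. These statements were known for $d=1$.

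The smooth model comes from the ring of polynomials that are integral at a totally invariant valuation.
\end{abstract}

\maketitle

\section{Introduction}
Let $f$ be an endomorphism of degree $q\geq 2$ of $\PP^d$ over a complete non-archimedean field $K$. A \emph{model} of $f$ is a flat projective $\cO_K$-scheme with generic fiber $\PP^d_K$ to which $f$ extends as an endomorphism. The best one can ask for is that $\PP^d_{\cO_K}$ be a model, after a field extension and a change of coordinates; $f$ then has \emph{potential good reduction}, see \cite{PST}. For $d\geq 2$ projective space has many singular degenerations, such as $\PP(1,1,4)$, so having a model is on its face a much weaker property.

When $d=1$, good reduction can be read off the dynamics on the Berkovich line. Favre and Rivera-Letelier proved that it is equivalent to the vanishing of the entropy \cite{FR1}. In residue characteristic $0$ they also found the maps whose equilibrium measure $\mu$ has Lyapunov exponent $\chi(f)=0$: the Julia set of such a map is a point or lies in a segment \cite[Th\'eor\`eme C, Corollaire D]{FR2}. See also the work of Luo \cite{Luo}. These proofs use the tree structure of the line.

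In higher dimension, Favre, Truong and Xie proved that a map with a model has zero topological entropy, and they conjectured the converse \cite[Theorem B, Conjecture 1]{FTX}. Favre proved that for a meromorphic family $(f_t)$ of complex endomorphisms, the sum of the Lyapunov exponents of $f_t$ is $(\chi(f)+o(1))\log|t|^{-1}$, where $f$ is the induced map over $\CC((t))$ and $\chi(f)$ is the sum of its exponents \cite{Fav}. To our knowledge, two problems have remained open for every $d\geq 2$: to characterize good reduction by ergodic invariants, and to characterize the maps with $\chi(f)=0$. We solve the first in residue characteristic $0$ and the second over Laurent series fields of characteristic $0$.

Our starting point is Halevi's construction of models of Abelian varieties \cite{Hal}, which builds on \cite{HR}. To a translation invariant generically stable type he attaches the ring of functions that are integral at that type. Its special fiber is integral. If the ring is finitely generated then it is generically smooth over $\cO_K$, and the group law, which extends birationally, turns it into a smooth model. We follow this plan with a totally invariant valuation in place of the generic type, and with the trace of $f$ in place of translations.

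\begin{theorem*}[Theorem \ref{T:good}]
Let $K$ be algebraically closed of residue characteristic $0$. The following are equivalent:
\begin{enumerate}
\item $f$ has potential good reduction.
\item $f$ has a model.
\item $h_{\mathrm{top}}(f)=0$ and $\chi(f)=0$.
\item $h_\mu(f)=0$ and $\chi(f)=0$.
\item Some divisorial point $x$ of the Berkovich space satisfies $f^{-1}(x)=\{x\}$.
\end{enumerate}
\end{theorem*}

This is not Conjecture 1 of \cite{FTX} as stated, since we do not claim that zero entropy forces $\chi(f)=0$. It determines exactly which maps of zero entropy satisfy the conclusion of that conjecture, and for these it gives the model $\PP^d_{\cO_K}$. The implication $(2)\Rightarrow(1)$ fails in characteristic $p$ (Remark \ref{R:p}).

With no assumption on the entropy we have the following.

\begin{theorem*}[Theorem \ref{T:skeleton}]
Let $K=k((t))$, with $k$ algebraically closed of characteristic $0$. The following are equivalent:
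\begin{enumerate}
\item $\chi(f)=0$.
\item The set of Abhyankar points is not $\mu$-negligible.
\item The Julia set $\supp\mu$ is contained in the skeleton of an snc model of $\PP^d$.
\end{enumerate}
\end{theorem*}

So the trichotomy of \cite{FR2} has a counterpart over $k((t))$ in every dimension. Either $\chi(f)>0$ and $\mu$ gives no mass to Abhyankar points; or $\chi(f)=0$, the Julia set lies in a finite simplicial complex and the entropy over the completed algebraic closure is positive; or $f$ has potential good reduction.

The geometric heart of the first theorem is the next statement. It plays the role of the construction of a group scheme in \cite[Section 4]{Hal}, except that finite generation is here part of the conclusion.

\begin{proposition*}[Proposition \ref{P:smooth}]
Let $f$ be defined over the function field of a pointed complex curve and let $x$ be a totally invariant divisorial point of multiplicity one. Then the ring of polynomials in $z_0,\dots,z_d$ that are integral at $x$ is a polynomial ring on $d+1$ linear forms.
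\end{proposition*}

Several other ideas are borrowed. The transfer operator estimate in Section \ref{S:iteration} is of the kind used by Dinh and Sibony \cite{DS} and, for valuations, by Gignac \cite{Gig}. The use of bounded complements to produce quasi-monomial valuations is due to Xu \cite{Xu} and Blum--Liu--Xu \cite{BLX}. Our use of the trace imitates Frobenius splitting; for related arguments with endomorphisms see \cite{BH,KT}. Log Calabi--Yau structures attached to complex endomorphisms of $\PP^d$ are studied in \cite{LM}.

\section{Preliminaries and notation}

\subsection*{Valued fields}
Throughout, $K$ is complete for a non-trivial non-archimedean absolute value and its residue field $\widetilde K$ has characteristic $0$. We put $X=\PP^d_K$, $N=d+1$ and $R=\bigoplus_m R_m=K[z_0,\dots,z_d]$.

A point $w$ of the Berkovich space $\Xan$ consists of a point of the scheme $X$, its \emph{support}, and an absolute value on the residue field of that point. If the support is the generic point we call $w$ a \emph{valuation} and write $\cO_w\subseteq K(X)$ for its ring. A valuation is \emph{divisorial} if its residue field has transcendence degree $d$ over $\widetilde K$. It is \emph{Abhyankar} if this transcendence degree and the rational rank of $|K(X)^\times|/|K^\times|$ add up to $d$. The Gauss point is denoted by $x_G$. For $s\in R_m$ let
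\[u_s=-\log\frac{|s|}{\max_i|z_i|^m}:\Xan\to(-\infty,+\infty].\]
We call $s$ \emph{primitive} if $u_s(x_G)=0$; then $u_s\geq 0$.

We will use Robinson's theorem that the theory of algebraically closed non-trivially valued fields of residue characteristic $0$ is complete and model complete \cite{Rob}. In this theory the residue field is a pure algebraically closed field, so Zariski density of a definable subset of $\widetilde K^d$ is a first order condition on the parameters.

\subsection*{Dynamics}
Fix a lift $F=(F_0,\dots,F_d)$ of $f$. Let $J_n$ be the Jacobian determinant of $F^n$, and $J=J_1\in R_{N(q-1)}$. The Green function $g=-\lim_n q^{-n}\min_i u_{(F^n)_i}$ is continuous on $\Xan$. For $s\in R_m$ put $\hu_s=u_s+mg$, so that $\hu_{F^*s}=\hu_s\circ f$. The transfer operator is
\[\Lambda\psi(w)=q^{-d}\sum_{f(w')=w}\deg_{w'}(f)\,\psi(w').\]
The local degrees are positive integers that add up to $q^d$ on each fiber. At a valuation the local degree is the degree of the extension of completed fields.

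\begin{fact}\label{F:mu}
\begin{enumerate}
\item \cite{CL,Gig} The operator $\Lambda$ preserves continuous functions, and the equilibrium measure $\mu$ is given by $\int\psi\,d\mu=\lim_n\Lambda^n\psi(x_G)$ for continuous $\psi$. It is invariant under both $f$ and $\Lambda$.
\item \cite[Th\'eor\`eme 4.1]{CLT} For primitive $s\in R_m$ the function $u_s$ is $\mu$-integrable and $\int u_s\,d\mu=O(m)$, with a constant independent of $s$.
\end{enumerate}
\end{fact}

The bound in (2) follows from the Mahler formula of \cite{CLT}. It writes the integral as a difference of two local heights, each of which changes by $O(m)$ when the canonical metric is replaced by the standard one.

The Lyapunov exponent $\chi(f)=\int\log\|\det df\|\,d\mu$ does not depend on the continuous metric used on the canonical bundle. With the canonical metric it reads
\[\chi=\chi(f)=-\int\hu_J\,d\mu.\]

\subsection*{Birational geometry}
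Here varieties are over an algebraically closed field of characteristic $0$ and $(S,0)$ is a smooth pointed curve, which we shrink around $0$ whenever convenient. We follow the terminology of \cite{Kol}. A variety $\cX$, projective over $S$ with connected fibers, is \emph{of Fano type} over $S$ if there is a klt pair $(\cX,\Delta)$ with $\Delta$ big over $S$ and $K_\cX+\Delta\sim_\QQ 0$ over $S$.

\begin{fact}\label{F:mmp}
\begin{enumerate}
\item \cite[Corollaries 1.3.2, 1.4.2]{BCHM} If $(\cX,\Delta)$ is a $\QQ$-factorial klt pair, projective over $S$, with $\Delta$ big over $S$, then some $(K_\cX+\Delta)$-MMP over $S$ terminates. If $\cX$ is $\QQ$-factorial and of Fano type over $S$, the same holds for any divisor in place of $K_\cX+\Delta$.
\item \cite[Theorem 1.1]{HMX} There is $\delta=\delta(d)\in(0,1)$ such that for every reduced divisor $E$ on a $\QQ$-factorial variety $\cX$ of dimension $d+1$, if $(\cX,(1-\delta)E)$ is klt then $(\cX,E)$ is lc.
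\item \cite[Theorem 1.8]{Bir} There is $M=M(d)\geq 1$ with the following property. Let $\cX$ be of dimension $d+1$ and of Fano type over $S$, and let $E$ be a reduced divisor with $(\cX,E)$ lc and $-(K_\cX+E)$ nef over $S$. Then over a neighborhood of $0$ there is $E^+\geq E$ with $(\cX,E^+)$ lc and $M(K_\cX+E^+)\sim 0$.
\item \cite{Bra} Let $p$ be a point of a complex klt variety. The smooth locus of a small conical neighborhood of $p$ has finite fundamental group.
\end{enumerate}
\end{fact}

The constants $\delta$ and $M$ are fixed from now on.

\subsection{The weight function}
Let $L$ be a valued function field of transcendence degree $d$ over $K$. The K\"ahler seminorm \cite{Tem} of $\eta\in\Omega^d_{L/K}$ is
\[\|\eta\|=\inf\{|a|:\ \eta=a\,\dlog b_1\wedge\dots\wedge\dlog b_d,\ a\in L,\ b_i\in L^\times\}.\]

\begin{definition}
Let $w\in\Xan$ be a valuation. Number the coordinates so that $|z_0|$ is maximal at $w$ and put $x_i=z_i/z_0$. The \emph{weight} of $w$ is $A(w)=-\log\|dx_1\wedge\dots\wedge dx_d\|_w\in[0,+\infty]$. At all other points we set $A=+\infty$. Finally $\hA=A+Ng$ and $\Xfin=\{A<+\infty\}$.
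\end{definition}

The following properties are known, see \cite{Tem,JM}. We include the short proofs.

\begin{lemma}\label{L:weight}
\begin{enumerate}
\item The seminorm of a form does not change in a finite extension of $L$. Abhyankar points lie in $\Xfin$.
\item $A$ is lower semicontinuous.
\item At $w\in\Xfin$ we have $|\partial b/\partial x_i|\leq e^{A(w)}|b|$ for all $b\in K(X)$, and $0\leq u_s(w)\leq mA(w)$ for all primitive $s\in R_m$.
\item $\hA\circ f^n=\hA+\hu_{J_n}$ at every valuation. In particular $f^{-1}(\Xfin)=\Xfin$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We will often use that
\begin{equation}\label{eq:dlog}
\dlog b=\sum_i\frac{b_i}{b}\dlog b_i\qquad\text{if } b=\sum_i b_i,
\end{equation}
where the coefficients are integral if $|b|=\max_i|b_i|$. It suffices to show that for $b\neq 0$ algebraic over $L$, the form $\dlog b$ is an integral combination of elements of $\dlog L^\times$. This holds for $b$ in the strict henselization, whose ring is ind-\'etale over that of $L$ and has the same value group. In residue characteristic $0$ every finite extension of the strict henselization has an orthogonal basis of radicals, so \eqref{eq:dlog} gives the general case.

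An Abhyankar point is monomial on $K(y)$ for some transcendence basis $y$. The derivations $y_i\partial/\partial y_i$ do not increase absolute values on $K(y)$, so $\|\bigwedge_i\dlog y_i\|=1$.

(2) On the closed set where $|z_0|$ is maximal,
\begin{equation}\label{eq:sup}
A=\sup\Big(\log|\det(\partial b_i/\partial x_j)|-\sum_i\log\max(|b_i|,\varepsilon)\Big),
\end{equation}
over all $b_1,\dots,b_d\in K[x]$ and $\varepsilon>0$. At valuations this follows from the definition by multilinearity. At other points take \'etale coordinates $b_i$ with $b_1$ vanishing on the support.

(3) For the first inequality, replace $dx_i$ by $db$ in $dx_1\wedge\dots\wedge dx_d$; the resulting form has seminorm at most $|b|$. For the second, let $x^\alpha$ be a monomial of maximal degree among those with a unit coefficient in $s(1,x)$. Then $1=|\partial^\alpha s(1,x)|\leq e^{mA(w)}|s(1,x)|$.

(4) Let $\Omega=z_0^N\,dx_1\wedge\dots\wedge dx_d$. Then $F^*\Omega=q^{-1}J\Omega$, and $-\log\|\Omega/s\|=\hA-\hu_s$ for $0\neq s\in R_N$. Apply (1) to $f^*(\Omega/s)$ and iterate.
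\end{proof}

Now let $K=k((t))$, with $k$ algebraically closed and $|t|=e^{-1}$; we refer to this as \emph{the discrete case}. We then write valuations additively. We view $t$ as a local parameter of a pointed curve $(S,0)$ over $k$ and put $Y=\PP^d\times S$. For a non-zero finitely generated $\cO_K$-submodule $V\subseteq R_{mN}$ define
\[W_V=A-\frac1m\min_{s\in V}u_s\quad\text{on }\Xfin,\]
and write $W_s$ if $V=\cO_Ks$. We call $V$ a \emph{lattice} if it spans $R_{mN}$. A lattice has a basis with coefficients in $k[t,t^{-1}]$, so it defines a fractional ideal on $Y$ that is trivial for $t\neq0$.

\begin{fact}[\cite{JM,MN}, {\cite[Section 8]{Tem}}]\label{F:logdisc}
In the discrete case, $\Xfin$ is the set of real valuations $w$ of $k(Y)/k$ with $w(t)=1$ and finite log discrepancy $A_Y(w)$, and $A=A_Y-1$. The Abhyankar points are the quasi-monomial ones. The divisorial points are the $w_E=\ord_E/\ord_E(t)$, for prime divisors $E$ over $Y$ with $\ord_E(t)>0$.

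Let $\cY\to\PP^d_{\cO_K}$ be a log resolution of $V$ and $t$, and let $r$ be the retraction onto the valuations that are monomial in the resulting snc divisor. Then $A$ and $W_V$ are affine on each face of this set, and $W_V(w)\geq W_V(r(w))$, with equality only if $w=r(w)$.
\end{fact}

We call $b(w_E)=\ord_E(t)$ the \emph{multiplicity} of $w_E$. If $V$ is a lattice, we can take for $\cY$ a modification of $Y$ that is an isomorphism over $t\neq 0$, that is, an \emph{snc model}. The image of $r$ is then a finite simplicial complex, the \emph{skeleton} $\Sk(\cY)$. In that case $W_V$ attains its minimum at a vertex of $\Sk(\cY)$, and all its minimizers lie in $\Sk(\cY)$.

\section{The weight function under iteration}\label{S:iteration}
In this section we average $A$ over iterated preimages. When $\chi=0$ the limit is minimal $\mu$-almost everywhere, and we use this to construct varieties of Fano type.

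\subsection{Equidistribution}
For $0\neq s\in R_m$ let $s^{(j)}$ be a primitive equation of the divisor $f^j_*\operatorname{div}(s)$. Its degree is $mq^{j(d-1)}$.

\begin{lemma}\label{L:equi}
On $\Xfin$ we have
\begin{equation}\label{eq:push}
\Lambda^j\hu_s-\int\hu_s\,d\mu=q^{-jd}\Big(\hu_{s^{(j)}}-\int\hu_{s^{(j)}}\,d\mu\Big)=O\big(mq^{-j}(1+A)\big),
\end{equation}
uniformly in $s$ and $j$. Moreover $\Lambda^n\psi(w)\to\int\psi\,d\mu$ for all $w\in\Xfin$ and all continuous $\psi$.
\end{lemma}
\begin{proof}
The norm under $f$ of the rational function $s^q/F_0^m$ is a constant times $(s^{(1)})^q/z_0^{mq^d}$. As $\Lambda\hu_{F_0}=\hu_{z_0}$, the function $\Lambda\hu_s-q^{-d}\hu_{s^{(1)}}$ is constant. Iterating, and integrating to find the constant, gives the first equality. The estimate follows from Fact \ref{F:mu}(2) and Lemma \ref{L:weight}(3).

The functions $\psi=\min_i\hu_{s_i}$, for forms $s_i$ of the same degree without common zeros, span a dense space of continuous functions. Fix such a $\psi$ and $n$. A general $\QQ$-linear combination $s$ of the $s_i$ satisfies $\hu_s=\psi$ on the finite set $f^{-n}\{w,x_G\}$. So \eqref{eq:push} gives $\Lambda^n\psi(w)-\Lambda^n\psi(x_G)=O(q^{-n})$, and Fact \ref{F:mu}(1) applies.
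\end{proof}

\begin{corollary}\label{C:finite}
If $\Gamma\subseteq\Xfin$ is finite and non-empty with $f^{-1}(\Gamma)\subseteq\Gamma$, then $\Gamma$ is a single point $x$, $\mu=\delta_x$ and $\chi=0$.
\end{corollary}
\begin{proof}
As $f$ is surjective, counting shows that $f^{-1}(\Gamma)=\Gamma$ and that $f$ permutes $\Gamma$. So for $x\in\Gamma$ we have $\Lambda^n\psi(x)=\psi(x)$ for infinitely many $n$, and $\mu=\delta_x$ by Lemma \ref{L:equi}. Finally $\hu_J(x)=0$ by Lemma \ref{L:weight}(4).
\end{proof}

\subsection{The postcritical weight}
Let $P_j=J^{(j)}$ and define on $\Xfin$
\[B_n=A-\sum_{j=1}^nq^{-jd}u_{P_j},\qquad B=\lim_nB_n.\]
By Lemma \ref{L:weight}(3) the sequence is non-increasing and converges uniformly on each compact set $\{A\leq T\}$. Hence $B$ is lower semicontinuous on these sets. Note that $\sum_{j\geq1}q^{-jd}\deg P_j=N$. So $B$ is the weight function of an anticanonical divisor, which may have infinitely many components.

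\begin{proposition}\label{P:B}
We have $\chi\geq 0$. If $\chi=0$ then $\mu(\Xfin)=1$, the function $B$ has a minimum $c$, and $B=c$ holds $\mu$-almost everywhere. In this case every preimage of a minimizer of $B$ is a minimizer.
\end{proposition}
\begin{proof}
Lemma \ref{L:weight}(4) gives $\Lambda^n\hA=\hA-\sum_{j=1}^n\Lambda^j\hu_J$. Substitute \eqref{eq:push}. The multiples of $g$ cancel in the limit, and we get
\begin{equation}\label{eq:limit}
\Lambda^n\hA-n\chi\longrightarrow B+\kappa\quad\text{on }\Xfin,\qquad\text{where }\kappa=\sum_{j\geq1}q^{-jd}\int\hu_{P_j}\,d\mu.
\end{equation}
Since $\hA$ is bounded below, $\chi\geq 0$.

Assume $\chi=0$. By Lemma \ref{L:equi} and lower semicontinuity, $B(w)+\kappa\geq\int\hA\,d\mu$ for every $w\in\Xfin$. Thus $\hA$ is integrable. Integrating the series that defines $B$ gives $\int(B+\kappa)\,d\mu=\int\hA\,d\mu$, so the inequality is an equality almost everywhere. The last assertion holds because $\Lambda B=B$, by \eqref{eq:limit}.
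\end{proof}

\begin{corollary}\label{C:dirac}
If $\chi=0$ and $h_\mu(f)=0$, then there is $x\in\Xfin$ with $f^{-1}(x)=\{x\}$.
\end{corollary}
\begin{proof}
Let $\mathcal B$ be the Borel $\sigma$-algebra. For a finite partition $\alpha$, zero entropy means $H(\alpha\mid\bigvee_{i\geq1}f^{-i}\alpha)=0$. Hence $\mathcal B=f^{-n}\mathcal B$ modulo null sets, for all $n$. The conditional expectation of a continuous $\psi$ with respect to $f^{-n}\mathcal B$ is $(\Lambda^n\psi)\circ f^n$. Therefore
\[\Big\|\psi-\int\psi\,d\mu\Big\|_{L^1}=\Big\|\Lambda^n\psi-\int\psi\,d\mu\Big\|_{L^1},\]
and the right side tends to $0$ by Lemma \ref{L:equi}, since $\mu(\Xfin)=1$. So $\mu=\delta_x$ with $x\in\Xfin$, and the $\Lambda$-invariance of $\mu$ gives $f^{-1}(x)=\{x\}$.
\end{proof}

\subsection{Extracting divisors}
In this subsection we are in the discrete case. For integers $n,T\geq1$ let $m=q^{nd}$ and $P=\prod_{j\leq n}P_j^{q^{(n-j)d}}$, and consider the lattice
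\[V_{n,T}=P\cdot\cO_K[z]_{mN-\deg P}+t^{mT}\cO_K[z]_{mN}.\]
It satisfies
\begin{equation}\label{eq:approx}
W_{V_{n,T}}=\max(B_n,A-T)\geq B.
\end{equation}
On any finite subset of $\Xfin$, the left side is as close to $B$ as we like once $n$ and $T$ are large.

\begin{proposition}\label{P:extract}
Let $V\subseteq R_{mN}$ be a lattice and let $w_i=w_{E_i}$, $1\leq i\leq r$, with $r\geq 1$, be divisorial points such that $b(w_i)(W_V(w_i)-\min W_V)<\delta$.
\begin{enumerate}
\item There is a $\QQ$-factorial variety $\cX$ of Fano type over $S$, equal to $Y$ over $t\neq0$, whose special fiber has exactly the components $E_1,\dots,E_r$.
\item There is $0\neq s\in R_{MN}$ with $W_s\geq0$ on $\Xfin$ and $W_s(w_i)=0$ for all $i$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Replacing $V$ by its square, assume $m\geq2$. Choose a rational number $\gamma<\min W_V$ with $b(w_i)(W_V(w_i)-\gamma)<\delta$ for all $i$. Let $\cY$ be an snc model which resolves $V$ and on which the $E_i$ appear. Let $s_0$ be a general $k$-linear combination of an algebraic basis of $V$. By Bertini's theorem the horizontal part $H$ of its divisor on $\cY$ is smooth and transversal to the special fiber. The form $(\Omega\wedge dt/t)^{\otimes m}/s_0$ has order $m(b(w_E)W_V(w_E)-1)$ along a component $E$ of the special fiber. Hence
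\[\Delta=\frac1mH+\sum_E\big(1-b(w_E)(W_V(w_E)-\gamma)\big)E\]
satisfies $K_\cY+\Delta\sim_\QQ0$. All its coefficients are less than $1$, and those of the $E_i$ exceed $1-\delta$.

Choose an effective $\QQ$-divisor $G$, whose support is the union of the components of the special fiber other than the $E_i$, such that $\Delta+G$ has coefficients in $[0,1)$. By Fact \ref{F:mmp}(1) an MMP for $K_\cY+\Delta+G\sim_\QQ G$ ends with a model $\cX$ on which the image of $G$ is nef over $S$. It changes nothing over $t\neq0$ and contracts only components of $G$. A nef divisor supported in a fiber is a multiple of that fiber, and $E_1$ does not occur in $G$. So all of $G$ is contracted. Thus $(\cX,\Delta_\cX)$ is klt, with $\Delta_\cX$ big over $S$ and $K_\cX+\Delta_\cX\sim_\QQ0$.

(2) Let $E=\sum_iE_i$ and run a $-(K_\cX+E)$-MMP over $S$. This divisor is ample on the fibers over $t\neq0$. So the MMP only changes the special fiber, and it ends with $\cX'$ on which $-(K_{\cX'}+E')$ is nef, $E'$ being the image of $E$. As $K_\cX+\Delta_\cX\sim_\QQ0$, the pair $(\cX',\Delta_{\cX'})$ is still klt. Hence $\cX'$ is of Fano type and $(\cX',E')$ is lc by Fact \ref{F:mmp}(2).

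Let $E^+\geq E'$ be given by Fact \ref{F:mmp}(3). By the negativity lemma, on a common resolution the pullback of $K_{\cX'}+E'$ is at least the pullback of $K_\cX+E$. So every $E_i$ has log discrepancy $0$ for the lc pair $(\cX',E^+)$. The $M$-canonical form with divisor $-ME^+$ has no zeros on the generic fiber, so it equals $(\Omega\wedge dt/t)^{\otimes M}/s$ with $s\in R_{MN}$. Then $W_s$ is the log discrepancy function of $(\cX',E^+)$.
\end{proof}

\section{Getting a smooth model}

\subsection{A totally invariant point is divisorial}
A point of $\Xfin$ need not be Abhyankar. As in the finiteness criterion of \cite[Section 3.3]{Hal}, we exploit the orthogonal basis that exists when a valuation extends uniquely along a finite map.

\begin{proposition}\label{P:divisorial}
Let $K$ be algebraically closed and let $x\in\Xfin$ satisfy $f^{-1}(x)=\{x\}$. Then over some complete algebraically closed extension $K'$ of $K$, the map $f$ has a totally invariant divisorial point.
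\end{proposition}
\begin{proof}
Give $L=K(X)$ the valuation $x$. The embedding $f^*:L\to L$ is isometric, so $L$ and $f^*L$ have the same value group. The valuation extends uniquely from $f^*L$ to $L$, and there is no defect in residue characteristic $0$. So the residue extension has degree $q^d$. Lifting a primitive element, we find a unit $\theta\in\cO_x$ whose powers $\theta^i$, $0\leq i<q^d$, are an orthonormal basis of $L$ over $f^*L$.

Let $K'$ be algebraically closed and spherically complete with $|K'^\times|=\mathbb R_{>0}$. Since $K$ is algebraically closed, the tensor norm on $L\otimes_KK'$ is multiplicative \cite[Section 3]{Poi}. It defines a valuation $x'$ fixed by $f$. The $\theta^i$ remain orthonormal, so $x'$ is totally invariant. The derivations $\partial/\partial x_i$ remain bounded, so $A(x')<\infty$. We may therefore assume $K=K'$. Then every finite dimensional subspace of $L$ has an orthonormal basis.

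Let $L_m=R_m/z_0^m\subseteq L$ and let $\cM_m$ be the $\cO_x$-module generated by the $\dlog b$ with $0\neq b\in L_m$. By \eqref{eq:dlog} it is generated by the $\dlog b$ for $b$ in an orthonormal basis of $L_m$.

\begin{claim}
There is $e$ such that $\cM_{qn}\subseteq\cO_x\cdot f^*\cM_{n+e}$ for all $n$.
\end{claim}
\begin{proof}[Proof of the claim]
Put $\varphi=F_0/z_0^q$. Differentiating the minimal polynomial of $\theta$, whose reduction is separable, shows that $\dlog\theta\in\cO_xf^*\cM_e$ for large $e$. Expanding $\varphi$ in the basis $(\theta^i)$ and using \eqref{eq:dlog}, we get the same for $\dlog\varphi$. Let $(\theta_i^\vee)$ be the dual basis for the trace form. For large $e$ there is also $0\neq a\in L_e$ with $f^*(a)\theta_i^\vee\in\varphi^{-e}L_{qe}$ for all $i$.

The space $\varphi^{-n}L_{qn}$ consists of the functions with poles bounded by $nf^*\{z_0=0\}$, so the trace maps it into $L_n$. Hence every non-zero $b\in L_{qn}$ can be written as
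\[b=\varphi^n\sum_if^*(a_i/a)\,\theta^i,\qquad a_i\in L_{n+e}.\]
The sum is orthogonal, so \eqref{eq:dlog} proves the claim.
\end{proof}

Let $\alpha_m$ be the maximum of the K\"ahler seminorm on $d$-fold wedges of elements of $\cM_m$. This sequence is non-decreasing, and it tends to $1$ because $A(x)<\infty$. By the claim and Lemma \ref{L:weight}(1), $\alpha_{qn}\leq\alpha_{n+e}$. So it is eventually constant. We obtain units $y_1,\dots,y_d\in\cO_x$ with $\|\bigwedge_i\dlog y_i\|=1$. As in the proof of Lemma \ref{L:weight}(3), the derivations $\partial/\partial y_i$ do not increase absolute values, and so every primitive polynomial in $y$ has absolute value $1$. Thus the residues of the $y_i$ are algebraically independent.
\end{proof}

\subsection{The ring of a totally invariant point}
Let $(S,0)$ be a smooth affine complex curve with local parameter $t$, and let $f$ be defined over $\CC(S)\subseteq\CC((t))$. We shrink $S$ so that $t$ vanishes only at $0$, $dt$ vanishes nowhere, and $F$ is a finite endomorphism of $\mathbb A^N\times(S\setminus 0)$. A divisorial point $x$ extends to the valuation
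\[\xi\Big(\sum_ms_m\Big)=\min_m\,x(s_m/z_0^m)\qquad(s_m\text{ homogeneous of degree }m)\]
of $\CC(S)(z_0,\dots,z_d)$. The analog of Halevi's ring is the graded $\CC[S]$-algebra
\[R^x=\{s\in\CC[S][t^{-1}][z_0,\dots,z_d]:\ \xi(s)\geq0\}.\]

\begin{proposition}\label{P:smooth}
Assume that $b(x)=1$ and $f^{-1}(x)=\{x\}$. After shrinking $S$, the ring $R^x$ is a polynomial ring over $\CC[S]$ on $N$ linear forms. In these coordinates $f$ extends to an endomorphism of $\PP^d\times S$.
\end{proposition}
\begin{proof}
Let $\cZ=\Spec R^x$, which is normal. Since $\xi$ is integer valued and $\xi(t)=1$, the special fiber $Z=\{t=0\}$ is integral and $\xi=\ord_Z$.

\begin{claim}
$R^x$ is finitely generated and $\cZ$ is klt.
\end{claim}
\begin{proof}[Proof of the claim]
By Corollary \ref{C:finite} and Proposition \ref{P:B}, the point $x$ minimizes $B$. By \eqref{eq:approx}, Proposition \ref{P:extract}(1) applies to $x$ and a suitable $V_{n,T}$. It gives a $\QQ$-factorial klt variety $\cX$ whose special fiber is the prime divisor $\operatorname{div}(t)$ defining $x$. Let $H\subseteq\cX$ be the closure of $\{z_0=0\}$. Modulo divisors pulled back from $S$, the class group of $\cX$ is generated by $H$. So $H$ is ample over $S$ and $-K_\cX\sim NH$ over $S$. We have $R^x=\bigoplus_mH^0(\cX,mH)$, which is finitely generated.

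Choose $r$ with $rH$ Cartier. The relative cone $\cZ/\mu_r=\Spec\bigoplus_mH^0(\cX,mrH)$ is klt, by the computation of \cite[Lemma 3.1]{Kol}: it is obtained by contracting the zero section of a line bundle on $\cX$, and that section has log discrepancy $N/r>0$. The group $\mu_r$ of roots of unity acts freely on $\cZ$ in codimension one, because $N\geq2$ and $z_0$ is a unit at the generic point of $Z$. So $\cZ$ is klt.
\end{proof}

Multiply $F$ by a power of $t$ so that $\xi(F_0)=0$. Then $\xi\circ F^*=\xi$. The residue degree of $f$ at $x$ is $q^d$, and $F_0$ is $z_0^q$ times a unit of $\cO_x$. So the residue degree of $F$ at $\xi$ is $q^N=\deg F$, and $\xi$ is its own unique extension along $F^*$. It follows that the characteristic polynomial of any $a\in R^x$ has coefficients in $F^*R^x$. Hence $F:\cZ\to\cZ$ is a finite surjective morphism, and the normalized trace
\[\tau=q^{-N}(F^*)^{-1}\circ\operatorname{Tr}\]
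maps $R^x$ to itself.

As $F^*t=t$, the map $F$ is \'etale at the generic point of $Z$. Comparing the orders along $Z$ of $dt\wedge dz_0\wedge\dots\wedge dz_d$ and of its pullback gives $\xi(J)=0$. Over $t\neq0$ the different of $F$ is generated by $J$. Therefore $\rho(a)=\tau(a/J)$ also maps $R^x$ to itself. We have
\[\rho(F^*(b)a)=b\rho(a),\qquad\rho(Ja)=\tau(a),\qquad\rho^n(J_n)=1.\]

\begin{claim}
There is a $\CC$-derivation $D$ of $R^x$ with $D(t)=1$.
\end{claim}
\begin{proof}[Proof of the claim]
Let $I$ be the set of all $D(t)$, for $\CC$-derivations $D$ of $R^x$. It is a homogeneous ideal. It contains a power of $t$, since $R^x$ is finitely generated. It is not contained in $tR^x$, since $\cZ\to S$ is smooth at the generic point of $Z$. So its zero set $\Sigma$ is a proper closed subset of $Z$. If $D$ is a derivation of $R^x$ then so is $\rho\circ D\circ F^*$. Hence $\rho(I)\subseteq I$, and consequently $\tau(I)\subseteq I$.

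For $a\in I$ all the $\tau(a^j)$, $j\geq1$, lie in $I$. By Newton's identities, $a^{q^N}\in F^*(I)R^x$. This means that $F^{-1}(\Sigma)\subseteq\Sigma$. The decreasing sequence $F^{-n}(\Sigma)$ stabilizes and $F$ is surjective, so $F^{-1}(\Sigma)=\Sigma$. The ideal $I$ does not depend on $F$. We may thus pass to an iterate and assume that $F$ maps every irreducible component of $\Sigma$ onto itself.

Suppose that $J$ does not vanish identically on some component $\Sigma_0$. Then neither does $J_n=\prod_{i<n}(F^i)^*J$. The variety $\Sigma_0$ is a cone of dimension at most $N-1$, and comparing Hilbert series shows that $F$ has degree $q^{\dim\Sigma_0}$ on it. Let $p\in\Sigma_0$ be very general. For every $n$, the set $F^{-n}(p)$ lies in $\Sigma_0$, has at most $q^{n(N-1)}$ points and avoids the zeros of $J_n$. The local degrees of $F^n:\cZ\to\cZ$ at these points add up to $q^{nN}$, so one of them is at least $q^n$. The corresponding map of normal analytic germs is \'etale in codimension one: over $t\neq0$ because $J_n$ does not vanish, and along $Z$ as noted above. By purity it gives a connected \'etale cover, of degree at least $q^n$, of the smooth locus of a small neighborhood of $p$. For large $n$ this contradicts Fact \ref{F:mmp}(4).

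So $J$, and with it every $(F^i)^*J$, vanishes on $\Sigma$. Then $J_n\in(\sqrt I)^n\subseteq I$ for large $n$, and $1=\rho^n(J_n)\in I$.
\end{proof}

Replace $D$ by its homogeneous component of degree $0$. It then defines a connection on the finite $\CC[S]$-module $Q=R^x_+/(R^x_+)^2$, where $R^x_+$ is the part of positive degree. A coherent module with a connection is locally free. Over $t\neq0$ the module $Q$ has rank $N$ and is concentrated in degree $1$, so the same holds everywhere. After shrinking $S$, the algebra $R^x$ is thus generated by $N$ linear forms, which are algebraically independent. Finally $F^*$ is a finite graded endomorphism of $R^x$, so it induces an endomorphism of $\operatorname{Proj}R^x=\PP^d\times S$.
\end{proof}

\subsection{The criterion}
It remains to pass from curves to arbitrary valued fields.

\begin{proposition}\label{P:transfer}
Let $K$ be algebraically closed. If $f$ has a totally invariant divisorial point $x$, then some $\mathrm{PGL}_N(K)$-conjugate of $f$ extends to an endomorphism of $\PP^d_{\cO_K}$.
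\end{proposition}
\begin{proof}
The conclusion is a first order condition on $f$: some conjugate has a lift with integral coefficients and unit resultant. We now put the hypothesis in first order form.

Choose units $y=(y_1,\dots,y_d)$ of $\cO_x$ with algebraically independent residues. The Gauss valuation of $K(y)$ has finitely many extensions to $K(X)$. So there is a quantifier-free definable set $U\subseteq X$, on which $y$ is defined and integral, whose formula is satisfied by $x$ and by no other of these extensions. At $x$, each $\res(y_i\circ f)$ is algebraic over $\widetilde K(\res y)$. Choose polynomials $Q_i$ over $\widetilde K$ with $Q_i(\res y,\res(y_i\circ f))=0$ at $x$, whose leading coefficients in the last variable do not vanish at $\res y$. Let $U'\subseteq U\cap f^{-1}(U)$ be the set defined by these equations and inequations. Then
\begin{enumerate}
\item[(a)] the image of $U$ under $\res\circ y$ is Zariski dense in $\widetilde K^d$;
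\item[(b)] the image of $f^{-1}(U)\setminus U'$ under $\res\circ y\circ f$ is not Zariski dense.
\end{enumerate}
Indeed, a definable subset of $\widetilde K^d$ is dense exactly when it acquires, in an elementary extension, a point generic over $\widetilde K$. This gives (a). If $f(p)\in U$ and $\res y(f(p))$ is generic, then $f(p)$ induces the valuation $x$. So does $p$, by total invariance, and then $p\in U'$. This gives (b).

Conversely, suppose that data of this shape satisfy (a) and (b) over some algebraically closed valued field. Let $\Gamma$ be the set of valuations that satisfy the formula of $U$ and at which $\res y$ is algebraically independent. It is a finite set of divisorial valuations, and it is non-empty by (a). By (b), a preimage of an element of $\Gamma$ satisfies the formula of $U'$. The equations $Q_i$ then force $\res y$ to be algebraically independent there. So $f^{-1}(\Gamma)\subseteq\Gamma$.

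Conditions (a) and (b) are first order in the parameters. By completeness, it suffices to prove that they imply the conclusion over the algebraic closure of $\CC(t)$, with an extension of the $t$-adic valuation. There $f$ is defined over $\CC(S)$ for some pointed curve $(S,0)$. The restrictions of the elements of $\Gamma$ to $\CC(S)(X)$ again form a finite set of divisorial points containing all its preimages. By Corollary \ref{C:finite} it is a single totally invariant point. After extracting a root of the local parameter, this point has multiplicity one, by Abhyankar's lemma. Now apply Proposition \ref{P:smooth}.
\end{proof}

\begin{theorem}\label{T:good}
Let $K$ be complete and algebraically closed of residue characteristic $0$, and let $f$ be an endomorphism of $\PP^d_K$ of degree at least $2$. The following are equivalent:
\begin{enumerate}
\item Some $\mathrm{PGL}_{d+1}(K)$-conjugate of $f$ extends to an endomorphism of $\PP^d_{\cO_K}$.
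\item $f$ extends to an endomorphism of some flat projective $\cO_K$-scheme with generic fiber $\PP^d_K$.
\item $h_{\mathrm{top}}(f)=0$ and $\chi(f)=0$.
\item $h_\mu(f)=0$ and $\chi(f)=0$.
\item $f$ has a totally invariant divisorial point.
\end{enumerate}
\end{theorem}
\begin{proof}
$(1)\implies(2)$ is trivial, and $(5)\implies(1)$ is Proposition \ref{P:transfer}.

$(2)\implies(3),(5)$. The special fiber of the model has pure dimension $d$. Let $\Gamma\subseteq\Xan$ be the set of points that reduce to one of its generic points. It is non-empty, since reduction is surjective. The points reducing to a given generic point all extend the Gauss valuation on lifts of a transcendence basis of its residue field. So $\Gamma$ is finite and consists of divisorial points. By dimension, a point of the special fiber that maps to a generic point is itself generic. Thus $f^{-1}(\Gamma)\subseteq\Gamma$, and Corollary \ref{C:finite} gives (5) and $\chi=0$. The topological entropy vanishes by \cite[Theorem B]{FTX}.

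$(3)\implies(4)$. We have $h_\mu(f)\leq h_{\mathrm{top}}(f)$ by the variational principle.

$(4)\implies(1)$. By Corollary \ref{C:dirac} and Propositions \ref{P:divisorial} and \ref{P:transfer}, condition (1) holds over an algebraically closed extension of $K$. By model completeness it holds over $K$.
\end{proof}

\begin{remark}\label{R:p}
Let $K$ have characteristic $p>0$ and let $0<|\varepsilon|<1$. Put $h=\varepsilon^{-p}(z_2^p+z_0z_1^{p-1})$ and
\[F=(z_0^p,\ z_1^p,\ \varepsilon h-z_0z_1^{p-1}).\]
Then $F^*h=h^p$, so $\operatorname{Proj}\cO_K[z_0,z_1,z_2,h]$ is a model of $f$. Its special fiber is the surface $z_2^p+z_0z_1^{p-1}=0$ in $\PP(1,1,1,p)$, and $\mu$ is the Dirac mass at the corresponding divisorial point. At this point the residues of $z_0,z_1,z_2$ are linearly independent but algebraically dependent, so it is not the Gauss point in any coordinates. Thus (2) holds and (1) fails.
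\end{remark}

\section{Maps with vanishing exponent}
In this section we are in the discrete case. The first step is to find one Abhyankar minimizer of $B$, by the method of \cite{Xu}.

\begin{lemma}\label{L:qm}
If $\chi=0$, then $B$ attains its minimum $c$ at an Abhyankar point.
\end{lemma}
\begin{proof}
Choose $T$ such that $A-T\leq c$ at some minimizer of $B$. By \eqref{eq:approx}, $\min W_{V_{n,T}}$ decreases to $c$. Let $w_n$ be a divisorial minimizer of $W_{V_{n,T}}$. Then $B(w_n)\to c$, and $A(w_n)\leq T'$ for some constant $T'$. Fix a non-principal ultrafilter on $\mathbb N$; all limits below are taken along it. The point $w=\lim w_n$ satisfies $A(w)\leq T'$ and $B(w)=c$, by lower semicontinuity. We show that it is Abhyankar.

Proposition \ref{P:extract}(2) gives $s_n\in R_{MN}$ with $W_{s_n}\geq0$ and $W_{s_n}(w_n)=0$. As $u_{s_n}(w_n)=MA(w_n)\geq0$, Lemma \ref{L:weight}(3) shows that the coefficients of $s_n$ have order at least $-MNT'$ in $t$. Fix an integer $e>MT'$ and let $V_n=\cO_Ks_n+t^e\cO_K[z]_{MN}$. Then $W_{V_n}\geq0$ and $W_{V_n}(w_n)=0$. Discarding the terms of $s_n$ of order at least $e$ does not change $V_n$. So we may assume that the $s_n$ lie in one finite dimensional $k$-vector space.

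Let $k^*$ be the ultrapower of $k$. The sequence $(s_n)$ defines a form, and hence a lattice $V^*$, over $k^*((t))$. By simultaneous log resolution over a stratification of the space of coefficients, the condition $W_V\geq0$ is constructible. So $W_{V^*}\geq0$.

A non-zero element of $k^*(t)(X)$ is represented by a sequence of $a_n\in k(t)(X)$ of bounded degree. The numbers $w_n(a_n)$ are bounded, by Lemma \ref{L:weight}(3). Their limit defines a real valuation $w^*$, trivial on $k^*$, which restricts to $w$. By density, it is enough to use polynomials with coefficients in $k^*[t,t^{-1}]$ in \eqref{eq:sup}. This gives $A(w^*)\leq\lim A(w_n)$, and so $W_{V^*}(w^*)\leq0$. Hence $w^*$ minimizes $W_{V^*}$, and it is quasi-monomial by Fact \ref{F:logdisc}.

Thus $w^*$ satisfies equality in Abhyankar's inequality over $k^*$. Finitely many elements witness this, and they lie in $k_1(t)(X)$ for some finitely generated extension $k_1$ of $k$ inside $k^*$. Since $w^*$ is trivial on $k_1$, equality holds for $k_1(t)(X)$ over $k$. It then holds for the subfield $k(t)(X)$ as well.
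\end{proof}

Next we repeat the construction of $R^x$ with a set of points in place of $x$, and with sections of $-MK_X$ in place of polynomials. For a set $\cD\subseteq\Xfin$ let
\[\cL(\cD)=\{s\in R_{MN}:\ u_s(w)\geq MA(w)\text{ for all }w\in\cD\}.\]
These are the $s$ for which $s/\Omega^{\otimes M}$ has K\"ahler norm at most $1$ on $\cD$.

\begin{lemma}\label{L:one}
If $\chi=0$, there is a non-zero finitely generated submodule $\cL\subseteq R_{MN}$ such that $W_\cL\geq0$ on $\Xfin$, with equality at every Abhyankar minimizer of $B$.
\end{lemma}
\begin{proof}
Let $\cD$ be the set of divisorial points $v$ with $b(v)(B(v)-c)<\delta$.

Let $w$ be an Abhyankar minimizer. On some birational model of $Y$ it is monomial, with weights $\alpha\in\mathbb R_{>0}^r$, in local coordinates in which $t$ is a unit times a monomial with exponents $b_1,\dots,b_r$. Consider the monomial valuations with weights in $\sigma=\{\alpha'\in\mathbb R^r_{>0}:\sum_ib_i\alpha'_i=1\}$. On $\sigma$ the function $A$ is affine and each $u_s$ is concave. So $B$ is a finite convex function on $\sigma$, and it is Lipschitz near $\alpha$.

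For every $\varepsilon>0$, Dirichlet's theorem gives an integer $n\geq1$ and $\beta\in\mathbb Z^r$ with $|n\alpha-\beta|<\varepsilon$. If $\varepsilon$ is small then $\sum_ib_i\beta_i=n$ and $\beta/n\in\sigma$. This point is divisorial of multiplicity at most $n$, and $n(B(\beta/n)-c)=O(\varepsilon)$. Hence $w$ is a limit, inside $\sigma$, of points of $\cD$. In particular $\cD\neq\emptyset$, by Lemma \ref{L:qm}.

Let $\cD'\subseteq\cD$ be finite and non-empty. Then $\cL(\cD')$ is a lattice, by Lemma \ref{L:weight}(3). By \eqref{eq:approx} we can apply Proposition \ref{P:extract}(2) to $\cD'$ and a suitable $V_{n,T}$. The resulting $s$ lies in $\cL(\cD')$, so $W_{\cL(\cD')}\geq W_s\geq0$.

Put $\cL=\cL(\cD)$, the intersection of this filtered family of lattices. Since $\cO_K$ is complete, Chevalley's lemma gives, for every $e$, some $\cD'$ with $\cL(\cD')\subseteq\cL+t^e\cO_K[z]_{MN}$. Given $v\in\Xfin$, take $e>MA(v)$. As $W_{\cL(\cD')}(v)\geq0$, some $s\in\cL$ has $u_s(v)\leq MA(v)$. So $\cL\neq0$ and $W_\cL\geq0$. By definition $W_\cL\leq0$ on $\cD$, and by continuity on $\sigma$ we get $W_\cL(w)=0$.
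\end{proof}

The module $\cL$ need not be a lattice, so the zero set of $W_\cL$ may be unbounded. The next lemma shows that backward orbits stay in a bounded part of it.

\begin{lemma}\label{L:bounded}
Assume that $\chi=0$ and let $w$ be an Abhyankar minimizer of $B$. For some $n\geq1$, the function $A$ is bounded on $\bigcup_{j\geq0}f^{-nj}(w)$.
\end{lemma}
\begin{proof}
Let $\Pi=\bigcup_{j\geq0}f^{-j}(w)$. By Proposition \ref{P:B} it consists of Abhyankar minimizers of $B$. By Lemma \ref{L:one} and Fact \ref{F:logdisc}, they are all monomial on one log resolution of $\cL$ and $t$. The set of these monomial valuations becomes compact once we allow infinite weights along the horizontal components. The added points are not valuations, and their supports are images of generic points of horizontal strata. Let $\partial\Pi$ be the set of points of $\overline\Pi$ that are not valuations. We conclude that the set $\Xi$ of supports of points of $\partial\Pi$ is finite, and that a sequence in $\Pi$ along which $A\to\infty$ accumulates only on $\partial\Pi$.

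We have $f^{-1}(\overline\Pi)\subseteq\overline\Pi$. Indeed, if a continuous $\psi\geq0$ vanishes on $\overline\Pi$, then $\Lambda\psi$ vanishes on $\Pi$, hence on $\overline\Pi$, and so $\psi$ vanishes on $f^{-1}(\overline\Pi)$. Since absolute values extend to finite field extensions, it follows that $f^{-1}(\Xi)\subseteq\Xi$. As $\Xi$ is finite, there is $n$ with $f^{-n}(\zeta)=\{\zeta\}$ for all $\zeta\in\Xi$. The residue degree of $f^n$ at $\zeta$ is $q^{n\dim\overline{\{\zeta\}}}<q^{nd}$, so $f^n$ is ramified at $\zeta$. Hence $\hu_{J_n}=+\infty$ on $\partial\Pi$.

By continuity of $\hu_{J_n}$, there is $T\geq\hA(w)$ such that $\hu_{J_n}>0$ on $\Pi\cap\{\hA>T\}$. By Lemma \ref{L:weight}(4), the set $\Pi\cap\{\hA\leq T\}$ then contains its preimage under $f^n$.
\end{proof}

\begin{theorem}\label{T:skeleton}
Let $k$ be algebraically closed of characteristic $0$ and let $f$ be an endomorphism of $\PP^d_{k((t))}$ of degree at least $2$. Then $\chi(f)\geq0$, and the following are equivalent:
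\begin{enumerate}
\item $\chi(f)=0$.
\item The set of Abhyankar points is not $\mu$-negligible.
\item $\supp\mu\subseteq\Sk(\cY)$ for some snc model $\cY$.
\end{enumerate}
\end{theorem}
\begin{proof}
The inequality is in Proposition \ref{P:B}, and $(3)\implies(2)$ is clear.

$(1)\implies(3)$. Take $w$, $\cL$ and $n$ from Lemmas \ref{L:qm}, \ref{L:one} and \ref{L:bounded}, and put $\Pi'=\bigcup_jf^{-nj}(w)$. Choose an integer $e\geq M\sup_{\Pi'}A$ and let $V=\cL+t^e\cO_K[z]_{MN}$. This is a lattice. The function $W_V=\max(W_\cL,A-e/M)$ is non-negative and vanishes on $\Pi'$. So $\Pi'\subseteq\Sk(\cY)$ for an snc model $\cY$ resolving $V$. The skeleton is closed, and $\supp\mu\subseteq\overline{\Pi'}$ by Lemma \ref{L:equi}.

$(2)\implies(1)$. We have $\mu(\Xfin)>0$ by Lemma \ref{L:weight}(1). The set $\Xfin$ is totally invariant, so for continuous $\psi$ Lemma \ref{L:equi} gives
\[\int_{\Xfin}\psi\,d\mu=\int_{\Xfin}\Lambda^n\psi\,d\mu\longrightarrow\mu(\Xfin)\int\psi\,d\mu.\]
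Hence $\mu(\Xfin)=1$. The functions $\min(\hA,T)\circ f-\min(\hA,T)$ have integral $0$ and are dominated by $|\hu_J|$. They converge almost everywhere to $\hu_J$ as $T\to\infty$. So $\chi=-\int\hu_J\,d\mu=0$.
\end{proof}

Our proof of $(1)\implies(3)$ uses multiplicities of divisorial points, and hence the discreteness of the valuation.

\begin{question}
Let $K$ be an arbitrary complete field of residue characteristic $0$. If $\chi(f)=0$, is $\supp\mu$ contained in a finite polyhedron of Abhyankar points?
\end{question}

\end{document}
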